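\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathfrak A}
\newcommand{\calO}{\mathcal O}\newcommand{\calL}{\mathcal L}
\newcommand{\calT}{\mathcal T}\newcommand{\calV}{\mathcal V}
\newcommand{\calJ}{\mathcal J}\newcommand{\calE}{\mathcal E}
\newcommand{\La}{\Lambda}\newcommand{\Om}{\Omega}\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}\newcommand{\vp}{\varphi}
\renewcommand{\i}{\sqrt{-1}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
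\newcommand{\mh}{\mu\mathit{hom}}
\newcommand{\tp}{\mathrm{top}}\newcommand{\bt}{\mathrm{bot}}

\begin{document}
\title{Morse inequalities and the distance between\\ positive Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Riemannian metric on the space of exact positive Lagrangians in a Stein almost Calabi--Yau manifold induces a non-degenerate distance. This holds in every dimension, and with no uniform bound on the Lagrangian angle. We also prove that smooth geodesics minimize length in their homotopy class, and that special Lagrangians are absolute minimizers of Solomon's functional.

The proofs do not require solving the degenerate special Lagrangian equation. They rest on Morse inequalities in which the Lagrangian angle takes the place of the index. We establish the inequalities for semi-flat structures, using microlocal sheaves and generic complexes of line bundles, and then reduce every Stein almost Calabi--Yau manifold to the semi-flat case.
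\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The distance problem}
Let $(X,\omega,\Om)$ be an almost Calabi--Yau manifold, that is, a K\"ahler $n$-fold with a nowhere vanishing holomorphic $n$-form. An oriented Lagrangian $\La$ is {\it positive} if $\Re\Om|_\La>0$, and {\it special} if in addition $\Im\Om|_\La=0$. Fix a closed connected embedded positive Lagrangian, and let $\calO$ consist of the Lagrangians obtained from it by Hamiltonian isotopies through positive Lagrangians. A tangent vector to $\calO$ at $\La$ is a function $h$ with $\int_\La h\Re\Om=0$. Solomon \cite{S1,S2} introduced a metric and a functional on $\calO$ by
\[
\|h\|^2=\int_\La h^2\Re\Om,\qquad d\calJ(h)=-\int_\La h\Im\Om .
\]
The metric has non-positive curvature. When $\int_\La\Im\Om=0$, the functional is convex along geodesics and its critical points are the special Lagrangians.

In infinite dimensions these local statements have no automatic global consequences. The distance could vanish identically, as it does for the $L^p$ analogues of Hofer's metric. In K\"ahler geometry the corresponding problems were solved by constructing geodesics \cite{Ch}. Rubinstein--Solomon \cite{RS} began the analogous program for $\calO$. They identified the geodesic equation with the degenerate special Lagrangian equation and found weak solutions for graphs in $\C^n$. Stronger solutions are known under symmetry and near a given solution \cite{SY1,SY2}. The aim of this article is to obtain the global consequences directly.

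Unless stated otherwise, we assume that
\begin{equation}\label{Hyp}
\text{$X$ is Stein,\quad $\omega=-d\lambda$,\quad and $\lambda$ is exact on the Lagrangians of $\calO$.}
\end{equation}
No completeness, curvature or growth condition is imposed. Milnor fibers, Stenzel's metrics on $T^*S^n$, and Tian--Yau manifolds with exact K\"ahler form are examples.

\subsection{Results}
\begin{theorem}\label{DistThm}
For any distinct $\La_0,\La_1\in\calO$ there is $c_0>0$ such that every path in $\calO$ from $\La_0$ to $\La_1$, with velocity $h_t$, satisfies
\[
\int_0^1\!\!\int_{\La_t}|h_t|\Re\Om\,dt\ge c_0 .
\]
In particular, the Riemannian metric makes $\calO$ a metric space.
\end{theorem}

Solomon--Yuval \cite{SY1} proved non-degeneracy for $O(n)$-invariant spheres in Milnor fibers. Solomon--Yavetz \cite{SYa}, who pose the general question, recently proved it in compact $X$ with rational relative K\"ahler class for paths satisfying a uniform bound $|\Im\Om|<\eps^{-1}\Re\Om$. That bound makes $\Re\Om$ comparable to the volume form. The difficulty in Theorem~\ref{DistThm} is that, without it, pieces of arbitrarily large volume can move at almost no cost. On the mirror side, non-degeneracy for hypercritical phase is due to Chu--Collins--Lee \cite{CCL}.

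\begin{theorem}\label{GeodThm}
Every smooth geodesic in $\calO$ minimizes length among the paths homotopic to it with fixed endpoints.
\end{theorem}

\begin{theorem}\label{MinThm}
If $\La_0\in\calO$ is special, then $\calJ(\La)\ge\calJ(\La_0)$ for all $\La\in\calO$.
\end{theorem}

In his program for the Thomas--Yau conjecture, Y.~Li \cite{YLi} derived such a lower bound from two extra hypotheses on moduli spaces of holomorphic curves, automatic transversality and a positivity condition. Theorem~\ref{MinThm} needs neither. It also has a consequence outside the setting \eqref{Hyp}.

\begin{corollary}\label{LocCor}
A closed connected special Lagrangian in any almost Calabi--Yau manifold has a neighborhood $U$ such that $\int d\calJ\ge0$ along every path in $\calO$ that starts at it and stays in $U$.
\end{corollary}

We do not prove existence of geodesics, and we do not settle non-degeneracy for compact $X$.

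The common source of these results is the following. An increasing path of Legendrians determines a complex of sheaves. Given an angle $\alpha$, we construct a cohomology theory in which the part of the path with angle in $(\alpha-q\pi,\alpha-q\pi+\pi)$ contributes only to degree $q$, with density $|\Im(e^{-\i\alpha}\Om)|$. The theorems then follow from long exact sequences.

The model for such estimates is Demailly's holomorphic Morse inequalities \cite{De}, where the density is a determinant. We pass from the determinant to $\Im(e^{-\i\alpha}\Om)$ by operators $1-t\del$, whose effect on real-rootedness is well known \cite{LS,MSS}. Real-rooted polynomials enter the theory of stability conditions in the work of C.~Li \cite{CLi}, following Liu \cite{Liu}, and a sheaf-theoretic stability condition attached to $\Om$ is conjectured in \cite{HKKP}. Testing against generic complexes goes back to Faltings and King \cite{Fa,Ki}. The reduction to the semi-flat case uses versions of the Calabi ansatz \cite{JS}, Kn\"orrer periodicity \cite{AAK}, and doubling after a high-codimension embedding \cite{Gu,NS}. The proof of Theorem~\ref{DistThm} borrows from Viterbo's spectral invariants \cite{Vi} and Darvas' formula for the $L^1$ distance \cite{Da}.

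\subsection{Organization}
Sections~\ref{PosSec} and~\ref{SheafSec} fix conventions and state the results on sheaves that we use. Section~\ref{FlatSec} proves the Morse inequalities in the semi-flat case, and Section~\ref{StabSec} transfers them to Stein manifolds. Section~\ref{MinSec} proves Theorems~\ref{GeodThm} and~\ref{MinThm}. Section~\ref{DistSec} proves Theorem~\ref{DistThm}.

\section{The space of positive Lagrangians}\label{PosSec}
\subsection{Legendrian lifts}
Write $d^c=\i(\bar\del-\del)$. Solving $\bar\del u=\lambda^{0,1}$ shows that, up to an exact form, $\lambda=-d^c\psi$ with $\omega=dd^c\psi$. Equip $X\times\R$ with the contact form $dz-\lambda$, and let $T_c$ be translation by $c$ in $z$. An exact Lagrangian lifts to a Legendrian, which we denote by the same letter. The {\it velocity} of a path of Legendrians is $h=(dz-\lambda)(\del_t)$. It is a Hamiltonian for the path, with sign opposite to that of \cite{RS}. The path is {\it non-negative} if $h\ge0$.

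The form $(dz-\lambda)\wedge\Om$ is closed because $\omega\wedge\Om=0$, and exact because $H^{n+1}(X)=0$. So $\iint h\,\Om\,dt$ depends only on the endpoints of a Legendrian path. Once one element of $\calO$ is lifted, all elements thus acquire preferred lifts, for which velocities satisfy $\int h\Re\Om=0$. For the same reason $\calJ$ is single-valued. Put $V=\int_\La\Re\Om$.

\subsection{Gradings and weights}
A {\it grading} of an oriented Lagrangian plane $P$ is a real number $\theta$ with $\Om|_P=e^{\i\theta}|\Om|_P|$. Positive Lagrangians are graded by $|\theta|<\pi/2$. Suppose $P'$ is obtained from $P$ by rotating an orthonormal basis through angles $\vartheta_j\in(0,\pi)$. The Maslov index of the graded planes is
\begin{equation}\label{MaslovEq}
\mu(P,P')=\Big(\sum\vartheta_j+\theta-\theta'\Big)\Big/\pi .
\end{equation}
If $P,P'$ are the graphs of $A,A'$ in Darboux coordinates, with gradings related by linear interpolation, then $\mu(P,P')$ is the number of negative eigenvalues of $A'-A$.

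The {\it weight} of a path $\gamma$ of graded Legendrians is the measure $\mathfrak m_\gamma$ on $\R$ given by $\int f\,d\mathfrak m_\gamma=\iint f(\theta)h\,|\Om|\,dt$. We compare weights by testing against $1$-Lipschitz functions bounded by $1$. Set
\[
m^q_\alpha(\gamma)=\int_{\alpha-q\pi}^{\alpha-q\pi+\pi}|\sin(\theta-\alpha)|\,d\mathfrak m_\gamma .
\]
Then $\sum(-1)^qm^q_\alpha=\iint h\Im(e^{-\i\alpha}\Om)\,dt$. For a path of positive Lagrangians, $m^0_{-\pi/2}=\iint h\Re\Om\,dt$ and the other $m^q_{-\pi/2}$ vanish.

\section{Sheaves and crossings}\label{SheafSec}
By a sheaf we mean an object of the bounded derived category of sheaves on $\R^N\times\R$ over $\F=\Z/2$. We view $J^1\R^N$ inside the cosphere bundle so that $\F_{\{z\ge g\}}$ has microsupport $j^1g$. A {\it quantization} of a closed embedded Legendrian $\Sigma\subset J^1\R^N$ is a compactly supported sheaf with microsupport $\Sigma$ that is simple along $\Sigma$. We use the following known results.

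\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} {\it Transport} \cite{GKS}, \cite[\S3]{Ku}. Compactly supported contact isotopies act on sheaves. A quantization of one member of a smooth family of Legendrians over a convex set extends uniquely to the family. A non-negative path $\gamma$ induces a continuation morphism, which is compatible with concatenation and invariant under homotopy through non-negative paths. We denote its cone by $E_\gamma$. The morphism comes from a natural transformation attached to any non-negative contact isotopy inducing $\gamma$. The cone of this transformation is microsupported in the support of the isotopy, and vanishes on sheaves whose microsupport avoids that support.

\item\label{S2} {\it Invariance} \cite{GKS,Zh}. If one of $F,G$ moves along a non-negative path and their microsupports stay disjoint, continuation induces an isomorphism on $\Hom^*(F,G)$. Here and in \ref{S3}, $F$ may also be $\F_{\{z\ge g\}}$.

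\item\label{S3} {\it Sato's triangle} \cite[Proposition 3.18]{Ku}, \cite[\S4.3]{Ik}, \cite[\S4]{KL}. Suppose the microsupports of $F$ and $G_t=T_tG$ meet only for $t=0$, in a compact set $Z$. For small $t>0$ we have $\Hom^*(F,G_0)\cong\Hom^*(F,G_t)$ and a long exact sequence
\[
\to\Hom^q(F,G_{-t})\to\Hom^q(F,G_0)\to H^q(Z;\mh(F,G_0))\to .
\]
By \ref{S2}, the same holds for any non-negative path $G_t$ meeting $F$ only at $t=0$, provided it agrees with translation near $Z$, or has positive velocity on $Z$ and the Lagrangian projections are transverse there.

\item\label{S4} {\it Degrees} \cite[\S\S6.1, 7.2, 7.5]{KS}. A sheaf simple along a connected graded Legendrian has a unique shift, called {\it normalized}, with the following properties. Transport preserves normalization, and $\F_{\{z\ge g\}}$ is normalized. Let $F,G$ be normalized along Legendrians that are locally $j^1u,j^1u'$ in Darboux coordinates. If the grading of the second is $d\pi$ less than the one obtained by linear interpolation, then along the intersection
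\[
\mh(F,G)\cong R\Gamma_{\{u'\ge u\}}(\F)[-d].
\]
At a transverse point this is $\F[-\mu]$. If $u=u'$ near a point and $d=0$, a morphism with non-zero germ in $\mh$ is a microlocal isomorphism there, meaning that its cone has no microsupport there.

\item\label{S5} {\it Doubling} \cite[Parts 10, 11]{Gu}. If $\Sigma$ is closed with zero Maslov class, then $\Sigma\sqcup T_\sigma\Sigma$ has a quantization for small $\sigma>0$. By \ref{S1} this persists while $\sigma$ is less than the length of every Reeb chord.
\end{enumerate}

Let $\A\cong\R^{N+1}$ be the space of affine functions on $\R^N$, with Lebesgue measure. For a graded Lagrangian plane $P$ in $T^*\R^N$, define the density $W^q_0(P)$ on $P$ to be $|dy_1\wedge\dots\wedge dy_N|$ if $\mu(\R^N,P)=q$, and zero otherwise. It depends continuously on $P$. Let $S_A$ be the shear $(x,y)\mapsto(x,y-Ax)$. We write $W(S_AP)$ also for the pullback of this density to $P$.

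\begin{lemma}\label{CrossLemma}
Let $\gamma$ be a non-negative path of quantized Legendrians in which only one component $\Sigma_t$ moves, graded and normalized. Let $g$ be smooth.
\begin{enumerate}
\item We have
\[
\int_\A\dim\Hom^q(\F_{\{z\ge g+a\}},E_\gamma)\,da\le\iint h\,W_0^q(S_{\nabla^2g}T\Sigma_t)\,dt,
\]
and the alternating sums over $q$ of the two sides agree.
\item Suppose $\gamma$ is induced by an isotopy whose support meets $\Sigma_0$ and $\Sigma_1$ in sets of volume at most $v$. Then for $\eta>0$,
\[
\int_\A\dim\Hom^*\big(\cone(\F_{\{z\ge g+a\}}\to\F_{\{z\ge g+a+\eta\}}),E_\gamma\big)\,da\le C\eta v,
\]
where $C$ depends only on a bound for $\nabla^2g$ over that support.
\end{enumerate}
\end{lemma}
\begin{proof}
Send $(t,p)$, with $p\in\Sigma_t$, to the unique $a$ with $p\in j^1(g+a)$. The Jacobian of this map is $h\,|\det(dy-\nabla^2g\,dx)|$. For a regular value $a$ there are finitely many crossings. By \ref{S2}--\ref{S4}, each contributes one dimension, in the degree given by its Maslov index. The area formula gives (i). For (ii), translate $g$ instead of moving $\Sigma_t$. Only crossings in the microsupport of $E_\gamma$ contribute, each at most two dimensions.
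\end{proof}

For $a$ outside a bounded set, $\Hom^*(\F_{\{z\ge g+a\}},E_\gamma)=0$. Indeed, if the slope of $a$ is large, then no translate of $j^1(g+a)$ meets the microsupport, and high translates miss the support. It follows that $R\Gamma(E_\gamma)=0$, which handles low translates of any slope. Off a closed null set of $a$, these spaces and the maps between them are locally constant. So all the integrands below are measurable.

\section{Morse inequalities in the semi-flat case}\label{FlatSec}
A {\it semi-flat model} is $T^*\R^N$ with $\lambda=y\,dx$, together with a smooth function $\vp$ on $\R^N$ with $\Phi:=\nabla^2\vp>0$, the complex coordinates $\zeta=\nabla\vp(x)+\i y$, and a non-zero constant multiple $\Om$ of $d\zeta=d\zeta_1\wedge\dots\wedge d\zeta_N$.

We consider cohomological functors $H^*$ from sheaves to families of vector spaces over a finite measure space. For these, ``dimension'' and ``rank'' mean the integrals of the pointwise quantities.

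\begin{theorem}\label{FlatThm}
Fix a semi-flat model, $\alpha\in\R$, $\eta>0$, and finitely many paths $\gamma$ as in Lemma~\ref{CrossLemma}. There is a cohomological functor $H^*$, defined on sheaves supported in any prescribed compact set, such that each $\gamma$ satisfies
\begin{equation}\label{MorseEq}
\sum_q\big(\dim H^q(E_\gamma)-m^q_\alpha(\gamma)\big)_+\le\eta,\qquad
\Big|\sum_q(-1)^q\big(\dim H^q(E_\gamma)-m^q_\alpha(\gamma)\big)\Big|\le\eta .
\end{equation}
\end{theorem}

The proof is given at the end of this section. We may assume $\Om=d\zeta$ and, after changing $\alpha$ slightly, that $\beta:=N\pi/2-\alpha\notin\pi\Z$.

\subsection{Real-rooted polynomials}
Fix $\Phi>0$, and let $\del$ denote differentiation in the direction $\Phi$ on the space of symmetric matrices. Let $t_1,t_2,\dots$ be the numbers $1/(\beta+j\pi)$, $j=0,1,-1,2,-2,\dots$. Put $p_0=\det$ and $p_j=(1-t_j\del)p_{j-1}$. Euler's product for the sine gives
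\begin{equation}\label{EulerEq}
\lim_{l\to\infty}\sin\beta\cdot p_l(A)=\sin(\beta-\del)\det A=\Im\big(e^{-\i\alpha}\det(\Phi+\i A)\big).
\end{equation}
A {\it frame} is a basis $e_1,\dots,e_N$ with $\sum e_ie_i^T=\Phi$. The frames form a compact set.

\begin{lemma}\label{PolyLemma}
For real $A$, the polynomial $s\mapsto p_j(A+s\Phi)$ has only real roots. Let $\iota_j(A)$ be the number of positive ones. Let $w^q_j(A)$ equal $|p_j(A)|$ if $\iota_j(A)=q$, and zero otherwise. Then for each $A$ and $j\ge1$ there is a frame such that
\[
w^q_j(A)=w^q_{j-1}(A-Nt_je_ie_i^T)\qquad\text{for all $i$ and $q$.}
\]
\end{lemma}
\begin{proof}
Write $p=p_{j-1}$ and $t=t_j$, and assume inductively that $p(Z)\ne0$ when $\Im Z>0$. For such $Z$, the roots of $p(Z+s\Phi)$ lie in the lower half plane, so $\Im(\del p/p)<0$. Hence $p_j(Z)\ne0$, which gives real-rootedness.

Since $p$ is a linear combination of minors, it is affine along rank one lines. Any symmetric matrix has constant diagonal in some orthonormal basis. Applying this to $\Phi^{1/2}\nabla p(A)\Phi^{1/2}$ gives a frame for which the derivative of $p$ at $A$ along each $e_ie_i^T$ equals $\del p(A)/N$. Therefore
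\[
p(A-Nte_ie_i^T)=p_j(A).
\]

It remains to compare numbers of roots. The functions $w^q_j$ are continuous, so we may assume $p(A)p_j(A)\neq0$. Take the branch of $\arg p$ on $\{\Im Z>0\}$ that tends to $0$ along $Z+s\Phi$ as $s\to+\infty$. Its boundary value at $A$ is $\pi\iota_{j-1}(A)$, and likewise for $p_j$. Suppose $t>0$. Then
\[
\arg p_j-\arg p=\arg(1-t\del p/p)\in(0,\pi).
\]
Also $p(Z-\tau ee^T)=p(Z)(1-\tau\kappa)$ does not vanish for $\Im\tau\le0$, so $\kappa=0$ or $\Im\kappa<0$. Thus $\arg p(Z-Ntee^T)-\arg p(Z)\in[0,\pi)$. Consequently both $\iota_j(A)$ and $\iota_{j-1}(A-Nte_ie_i^T)$ exceed $\iota_{j-1}(A)$ by $0$ or $1$. The sign of $p_j(A)/p(A)$ decides which in both cases, so they are equal. The case $t<0$ is symmetric.
\end{proof}

\subsection{Test complexes}
Fix a large closed ball $\mathfrak B\subset\R^N$, and work over its interior. For an integer $k$, let $\Gamma=k^{-1}\Z^{N+1}\subset\A$ and
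\[
\calL(g)=\bigoplus_{a\in\Gamma}\F_{\{z\ge g+a\}} .
\]
If $c\in\Gamma$ and $g\le g'+c$, restriction defines a morphism $e^c:\calL(g)\to\calL(g')$ that takes the summand $a$ to the summand $a+c$. These morphisms compose as in the commutative group ring $R=\F[\Gamma]$. So the $\calL(g)$ behave like line bundles: complexes whose differentials are matrices of linear combinations of the $e^c$ can be tensored, with $\calL(g)\otimes\calL(g')=\calL(g+g')$. For such a complex $\calT$, write $\calT(g)=\calT\otimes\calL(g)$ and
\[
D^q(\calT,E)=\int_{\A/\Gamma}\dim\Hom^q(\calT(a),E)\,da .
\]
This is subadditive in exact triangles in either variable. For $\calT=\calL(g)$ it is the integral in Lemma~\ref{CrossLemma}(i).

Fix a large integer $\nu$, put $\eps_j=N|t_j|/\nu$, and let
\[
\calV_j=\begin{cases}
[\calL(0)^\nu\to\calL(\eps_j\vp)^{\nu+N}]\ \text{ in degrees $-1,0$},&t_j>0,\\
[\calL(-\eps_j\vp)^{\nu+N}\to\calL(0)^\nu]\ \text{ in degrees $0,1$},&t_j<0.
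\end{cases}
\]
Each matrix entry is a linear combination, with independent indeterminates as coefficients, of all $e^c$ such that $\eps_j\vp+c\ge0$ on $\mathfrak B$ and $c$ lies in a fixed large bounded set. Dimensions are taken over the field of rational functions in the indeterminates. Set
\[
\calT_j=\calV_1\otimes\dots\otimes\calV_j .
\]
Over the polynomial ring in the indeterminates, the complex computing $\Hom^*(\calT_j(g),E_\gamma)$ is filtered by finitely many complexes with finitely generated free cohomology. It is therefore perfect, and {\it specializing indeterminates can only increase $D^q$}. The point of the construction is that the specialization may be chosen anew for each small piece of the path.

Define continuous densities recursively by
\begin{equation}\label{RecEq}
W^q_j(x,P)=\min_{\text{frames of }\Phi(x)}\frac1N\sum_{i=1}^NW^q_{j-1}(x,S_{A_i}P),\qquad
A_i=\pm\eps_j\Big((\nu+i)e_ie_i^T+\sum_{i'<i}e_{i'}e_{i'}^T\Big),
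\end{equation}
where the sign is that of $t_j$.

\subsection{The local estimate}
A {\it cell of size $r$} is a path as in Lemma~\ref{CrossLemma} with the following properties. It is induced by an isotopy supported in a ball of radius $O(r)$, which meets the Legendrians in volume $O(r^N)$. There, the graded tangent planes are within $O(r^{1/2})$ of a fixed plane $P_0$ lying over a point $x_0$. The cone $E$ of a cell is locally constant outside a ball of radius $O(r)$, and so vanishes there. Let $U\subset\R^N$ be a ball of radius $O(r)$ about $x_0$ over which $E$ is supported, and let $v=\iint h\,d\mathrm{vol}\,dt$.

\begin{lemma}\label{CellLemma}
Fix $j$ and $\nu$. For a quadratic polynomial $g$,
\[
\limsup_{k\to\infty}N^{-j}D^q(\calT_j(g),E)\le v\big(W^q_j(x_0,S_{\nabla^2g}P_0)+o(1)\big)+O(r^{N+3})
\]
as $r\to0$, where the density is evaluated on an orthonormal basis of $P_0$. The estimate is uniform for $(x_0,P_0,\nabla^2g)$ in a compact set.
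\end{lemma}
\begin{proof}
The case $j=0$ is Lemma~\ref{CrossLemma}(i). We give the inductive step for $t_j>0$; for $t_j<0$, transpose all matrices. Write $\eps=\eps_j$. In Steps 1 and 2 we work over $U$.

{\it Step 1.} Let $\mathcal X$ be a complex with at most three terms whose cohomology sheaves are killed by $e^\eta$, for a constant $\eta=O(r^3)$. We claim that
\[
D^q(\mathcal X\otimes\calT_{j-1}(g),E)=O(r^{N+3}).
\]
Indeed, $e^{3\eta}$ vanishes on every twist $\mathcal X(g')$ in the derived category. So $\mathcal X(g')$ is a summand of $\mathcal X(g')\otimes\cone(e^{3\eta})$. Apply Lemma~\ref{CrossLemma}(ii) to each term, and filter $\calT_{j-1}$ by its terms. We call such a complex $\mathcal X$ negligible.

{\it Step 2.} Let $\rho$ be $\frac\eps2\langle e,x-x_0\rangle^2$ plus an affine function. Take the tangent planes to $\rho$ along an arithmetic progression of values of $\langle e,x-x_0\rangle$, with spacing $r^{3/2}$, covering $U$. Round them down to elements $l_s\in\Gamma$, with error $O(1/k)$. Let $\sigma_0$ and $\sigma_1$ be the sums of the $e^{-l_s}$ over even and odd $s$. For fixed $d\ge1$ consider
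\begin{equation}\label{PencilEq}
\calL(0)^d\longrightarrow\calL(\rho)^{d+1}\longrightarrow\calL((d+1)\rho).
\end{equation}
If $f_0,\dots,f_d$ is the basis of the middle term, the first map has columns $\sigma_1f_{i-1}-\sigma_0f_i$, and the second sends $f_i$ to $\sigma_0^{d-i}\sigma_1^i$. We claim that \eqref{PencilEq} is negligible for large $k$.

Fix $x\in U$, and let $\mathrm v$ be the valuation on $R$ with $\mathrm v(e^c)=c(x)$. The stalk of $\calL(g')$ at $(x,z)$ is $R/\{\mathrm v>z-g'(x)\}$, which is a module over the completion $\widehat R$. Both $\sigma_i$ satisfy $\mathrm v(\sigma_i)+\rho(x)\ge0$. The one containing the tangent plane nearest to $x$, say $\sigma_0$, has a unique term of least valuation, and $\mathrm v(\sigma_0)+\rho(x)=O(r^3)$. So $\sigma_0$ is a unit of $\widehat R$. The corresponding complex of free modules is split exact once $\sigma_0$ is inverted. The entries of the contraction are homogeneous in $\sigma_0,\sigma_1$, with a bounded power of $\sigma_0$ in the denominator. After multiplication by some $e^\eta$ with $\eta=O(r^3)$, the contraction therefore acts on the stalks of \eqref{PencilEq}. This proves the claim.

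{\it Step 3.} Choose a frame realizing the minimum in \eqref{RecEq} for the plane $S_{\nabla^2g}P_0$. Write the second order Taylor polynomial of $\eps\vp$ at $x_0$, minus $Cr^3$, as $\rho_1+\dots+\rho_N$, where $\rho_i$ is as in Step 2 with $e=e_i$. A sum of tangent planes to the $\rho_i$, one for each $i$, is tangent to this polynomial at a point within $O(r)$ of $x_0$. By strict convexity of $\vp$, for $C$ large it lies below $\eps\vp$ on all of $\mathfrak B$. Hence the product of the first maps of \eqref{PencilEq},
\[
\calL(0)^\nu\to\calL(\rho_1)^{\nu+1}\to\dots\to\calL(\rho_1+\dots+\rho_N)^{\nu+N}\xrightarrow{\ e^0\ }\calL(\eps\vp)^{\nu+N},
\]
is the restriction to $U$ of a specialization of $\calV_j$.

The cone of a composition is an iterated extension of the cones of the factors. The last cone is negligible. By Step 2, the $i$-th cone agrees up to a negligible complex with $\calL(g_i)$, where $g_i=\rho_1+\dots+\rho_{i-1}+(\nu+i)\rho_i$ has Hessian $A_i$. Thus
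\[
D^q(\calT_j(g),E)\le\sum_{i=1}^ND^q(\calT_{j-1}(g+g_i),E)+O(r^{N+3}),
\]
and the inductive hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{FlatThm}]
First transport all sheaves by the contact lift of a small rotation of $T^*\R^N=\C^N$, cut off far away. This changes the weights arbitrarily little. For all but countably many angles, the tangent planes that are not graphs then have measure zero with respect to $h\,d\mathrm{vol}\,dt$. Fix such an angle.

Next we divide $\gamma$ into cells. On a time interval of length $\delta=r^{5/2}$, the path has the form $j^1u_t$ in a Weinstein neighborhood of its initial Legendrian, with $u_t$ non-decreasing and $O(\delta)$ in $C^3$. Take a partition of unity $\chi_i$ at scale $r$, and replace this path by the one that adds the functions $\chi_iu_\delta$ one at a time. The two are homotopic through non-negative paths, so $E_\gamma$ is unchanged. Since $\delta/r^2=r^{1/2}$, each step is a cell. There are $O(r^{-N}/\delta)$ cells, so the terms $O(r^{N+3})$ in Lemma~\ref{CellLemma} sum to $O(r^{1/2})$. The complex $\calT_l$ does not depend on $r$. Letting $r\to0$ gives
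\[
\limsup_{k\to\infty}N^{-l}D^q(\calT_l,E_\gamma)\le\iint h\,W^q_l(x,T\Sigma_t)\,dt .
\]
Only finitely many $q$ occur, in a range independent of $k$ and $\nu$.

Now let $\nu\to\infty$. Then $A_i\to Nt_je_ie_i^T$, so $W^q_l$ converges locally uniformly. By Lemma~\ref{PolyLemma} and induction, its limit on the graph of $A$ is at most $w^q_l(A)|dx|$. Here the graph carries the grading $\theta(A)=\operatorname{tr}\tan^{-1}(\Phi^{-1}A)$; adding $\pi$ to the grading lowers all degrees by one. By Lemma~\ref{CrossLemma}(i), the normalized Euler characteristic $N^{-l}\sum(-1)^qD^q(\calT_l,E_\gamma)$ is the integral of $h$ against the form
\[
\prod_{j\le l}\frac{(\nu+N)e^{\mp\eps_j\del}-\nu}N\,\det A\;dx,
\]
which tends to $p_l(A)\,dx$.

Finally let $l\to\infty$. As $s$ increases from $0$ to $\infty$, the angle $\theta(A+s\Phi)$ increases from $\theta(A)$ to $N\pi/2$. So by \eqref{EulerEq}, if $\alpha-q\pi<\theta(A)<\alpha-q\pi+\pi$, then $\iota_l(A)=q+q_0$ for large $l$, where $q_0=\lfloor\beta/\pi\rfloor$. The forms $p_l\,dx$ are uniformly bounded, and $\sin\beta$ has sign $(-1)^{q_0}$. Define
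\[
H^q(E)=\big(\Hom^{q+q_0}(\calT_l(a),E)\big)_{a\in\A/\Gamma},\qquad\text{with measure } N^{-l}|\sin\beta|\,da .
\]
By dominated convergence, \eqref{MorseEq} holds if $l$, then $\nu$, then $k$ are chosen large.
\end{proof}

\section{Reduction to the semi-flat case}\label{StabSec}
Let $X$ be Stein. A {\it family} is a smooth family $(\La_b)_{b\in B}$ of closed connected graded Legendrians in $X\times\R$ with embedded Lagrangian projections, where $B$ is a product of compact intervals containing $0$. Each coordinate of $B$ is declared either {\it outer} or {\it inner}. A direction $\xi$ is {\it positive} if both $\xi$ and its outer part have non-negative velocity at every point of $B$. Positive directions form a convex cone, and we write $b\le b'$ if $b'-b$ is positive. Inner coordinates, and the family $F^+$ below, are needed only in Section~\ref{DistSec}.

\begin{theorem}\label{StabThm}
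Fix a family, finitely many segments $\gamma=[b,b']$ with $b\le b'$, and numbers $\alpha$ and $\eta>0$. There are families of Legendrians $\Sigma^\pm_b$ in some $J^1\R^N$, with quantizations $F^\pm_b$, such that the following hold.
\begin{enumerate}
\item There are continuation morphisms $F^\pm_b\to F^\pm_{b'}$ for $b\le b'$, and $F^-_b\to F^+_b$ for all $b$. All diagrams formed from them commute.
\item There is a functor $H^*$ such that, for each given segment, the cones of $F^\pm_b\to F^\pm_{b'}$ satisfy \eqref{MorseEq}, with $m^q_\alpha(\gamma)$ computed in $X$.
\end{enumerate}
\end{theorem}
The proof occupies the rest of this section.

\subsection{Stabilizations}
Let $Q=\prod_{j=1}^M[-L_j,L_j]\times[-\delta_j,\delta_j]\subset T^*\R^M$, with coordinates $(s,p)$. For each $j$ choose cutoff functions $\chi^1_j,\chi^2_j,\chi^3_j$, with values in $[0,1]$ and support in $(-L_j/2,L_j/2)$. We require that each equal $1$ near the support of the preceding one, that $\chi^1_j=1$ on an interval called the {\it core}, that $\{\chi^2_j=1\}$ be an interval, and that $\chi^2_j$ have no critical points where $0<\chi^2_j<1$. Put $\chi^a(s)=\prod_j\chi^a_j(s_j)$.

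Assign a level $a\in\{1,2,3\}$ to each coordinate of $B$, and let $b(s)$ be obtained from $b$ by multiplying each coordinate by the corresponding $\chi^a(s)$. The {\it lift} of $\La_b$ is the Legendrian for $dz-\lambda-p\,ds$ given by
\[
(x,z)\in\La_{b(s)},\qquad p_j=\text{the velocity of }\La_{b(s)}\text{ with respect to }s_j .
\]
We require $|p_j|<\delta_j$. Over the product of the cores, the lift is the product of $\La_b$ with the zero section. In this and the next two subsections, families may consist of compact Legendrians with corners that are stationary near the boundary, so that lifting can be iterated.

Let $K\subset X$ be a compact set containing the family. A {\it stabilization into} $(Y,\lambda_Y,\Om_Y)$ is a lift together with an embedding $\iota:U\times Q\to Y$, where $U$ is a neighborhood of $K$. We require that $\iota$ be {\it exact}, meaning that $\iota^*\lambda_Y-\lambda-p\,ds$ is exact, so that $\iota$ lifts to a strict contact embedding. We also fix a homotopy between the phase functions of $\iota^*\Om_Y$ and $\Om\wedge\bigwedge(ds_j+\i dp_j)$, which transfers gradings. In every case below it exists because the phases agree, or nearly agree, on product planes over $U\times\{0\}$. We allow $M=0$, and we allow $\Om_Y$ to be multiplied by a constant.

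The {\it error} of a stabilization on a segment is the distance between the weights of the segment and of its lift. Stabilizations can be composed, and the errors add. Call $X$ {\it reducible} if, for every family, every $K$ and every finite set of segments, there are stabilizations into semi-flat models with arbitrarily small error, and with the products $L_j\delta_j$ exceeding any prescribed sequence. We will prove the following.

\begin{prop}\label{RedProp}
If $X$ is Stein with holomorphically trivial tangent bundle, then $X$ is reducible.
\end{prop}

Taking $M=0$ shows that reducibility passes to limits. That is, $X$ is reducible if a neighborhood of each compact set has exact embeddings into reducible manifolds along which the pulled back volume forms converge uniformly to $\Om$. By Moser's argument, this applies whenever $(\lambda,\Om)$ is a $C^\infty$ limit on compact sets of reducible structures.

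\subsection{Quotients and hypersurfaces}
Suppose a function $f$ on $Y$ has complete Hamiltonian flow, and $\mathcal S$ is a transverse hypersurface meeting each trajectory at most once. Let $X=\mathcal S\cap\{f=0\}$. Near a compact subset of $X$, the characteristic foliation identifies $\mathcal S$ with $U\times[-\delta,\delta]$, the second coordinate being $p=f$. Flowing for time $s$ gives an embedding
\begin{equation}\label{BoxEq}
\iota:U\times\R\times[-\delta,\delta]\to Y,\qquad\iota^*\omega_Y=\omega+ds\wedge dp .
\end{equation}
It is exact for $\lambda=\lambda_Y|_X$, since the domain retracts to $U$.

\begin{lemma}\label{QuotLemma}
Suppose $Y$ is reducible, and each compact subset of $X$ has a neighborhood $U$ with an exact embedding \eqref{BoxEq}. Suppose $\iota^*\Om_Y$ is invariant under translation in $s$, and equals $\Om\wedge ds$ on $\{p=0\}$. Then $X$ is reducible.
\end{lemma}
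\begin{proof}
Choose the cutoffs to vary slowly enough that $|p|<\delta$. Keep their shape outside the core fixed, and let the length $L$ of the core tend to infinity. The core contributes $L$ times the original weight, and the rest contributes a bounded amount. Divide $\Om_Y$ by $L$.
\end{proof}

\begin{lemma}\label{HypLemma}
Let $X\subset Y$ be a regular zero set of a holomorphic function $G$, with $\Om_Y=\Om\wedge dG$ along $X$. Suppose the gradient flow of $\Re G$ is complete, and $(Y,e^{-kG^2}\Om_Y)$ is reducible for all $k>0$. Then $X$ is reducible.
\end{lemma}
\begin{proof}
The gradient flow of $\Re G$ is the Hamiltonian flow of $\Im G$. Take \eqref{BoxEq} with $f=\Im G$ and $\mathcal S=\{\Re G=0\}$. Since $\Re G$ increases with $s$, after shrinking $U$ and $\delta$ we have $\Re G^2\ge c>0$ for $|s|\ge1$. For $p=0$ and $|s|\le1$, the function $G=\kappa(x)s+O(s^2)$ is real, with $\kappa>0$ and $|G|\ge c|s|$.

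Fix a lift with core $[-1,1]$, slowly varying cutoffs, and $L$ as large as required. Use the form $\sqrt{k/\pi}\,e^{-kG^2}\Om_Y$, and let $k\to\infty$. The weight outside the core decays exponentially. On the core, the form restricts to $\sqrt{k/\pi}\,e^{-kG^2}(\kappa\,\Om+O(s))\wedge ds$, so the weight converges to the original one.
\end{proof}

\begin{lemma}\label{ExpLemma}
A semi-flat model with its volume form replaced by $e^{u(\zeta)}d\zeta$, where $u$ is entire, is reducible.
\end{lemma}
\begin{proof}
First consider $\Om=\ell_1\cdots\ell_m\,d\zeta$, where $\ell_j=a_j+\langle b_j,\zeta\rangle$, with $a_j\in\C$, $b_j\in\R^N$, and $\Re\ell_j>0$ everywhere. We use induction on $m$, the case $m=0$ being trivial. Drop the index from $\ell_m$, and set
\[
\vp_1(x,s)=\vp(x+s^2b/2)+(\Re a)s^2/2 .
\]
The Hessian of $\vp_1$ on a vector $(\dot x,\dot s)$ is $\Phi(\dot x+s\dot sb,\dot x+s\dot sb)+(\Re\ell)\dot s^2$, so it is positive definite. Define an exact embedding into $T^*\R^{N+1}$ by
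\[
\iota(x,y,s,p)=\big(x-s^2b/2,\ s\,;\ y,\ p+s\Im\ell\big).
\]
It pulls back the complex coordinates of the model $\vp_1$ to $(\zeta,\,s\ell+\i p)$. Hence it pulls back $\ell_1\cdots\ell_{m-1}\,d\zeta\wedge d\zeta_{N+1}$ to $\ell_1\cdots\ell_{m-1}\,d\zeta\wedge(\ell\,ds+\i dp)$. Lemma~\ref{QuotLemma} completes the induction.

For general $u$, fix a compact set, and modify $\vp$ far away so that $\nabla\vp$ is bounded. Approximate $u$ by a constant plus a finite sum of terms $c\langle b,\zeta\rangle^d$ with $b$ real. We have
\[
e^{c\langle b,\zeta\rangle^d}=\lim_{k\to\infty}\big(1+c\langle b,\zeta\rangle^d/k\big)^k .
\]
Up to a constant, the right side is a product of factors $a+\langle b,\zeta\rangle$ with $(-a)^d=-k/c$. For generic $c$, all the numbers $|\Re a|$ tend to infinity with $k$. So after changes of sign, all factors have positive real part everywhere. Now pass to the limit.
\end{proof}

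\subsection{Stein manifolds}
We refer to \cite{Fo} for the standard facts on Stein manifolds used here.

\begin{lemma}\label{EuclLemma}
Let $Y\subset\C^N$ be a closed complex submanifold with trivial tangent bundle, K\"ahler potential $|w|^2$, and any holomorphic volume form. Then $Y$ is reducible.
\end{lemma}
\begin{proof}
After increasing $N$, the normal bundle of $Y$ is trivial. By the Docquier--Grauert theorem, $Y$ is cut out transversely in a neighborhood by functions $G_1,\dots,G_r$. Multiplying $G_1$ by a unit, we may assume the given volume form is the residue of $dw/G_1\cdots G_r$. The intersection of $Y$ with a large closed ball is polynomially convex. By the Oka--Weil theorem, the $G_j$ can be approximated near it by entire functions. By Sard's theorem, after subtracting small constants, each $\{G_1=\dots=G_j=0\}$ is cut out transversely. Since reducibility passes to limits, it suffices to treat these entire functions. We may also alter the K\"ahler potential outside the ball.

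Embed $\C^N$ in $\C^{2N}$ by $\zeta=(w,-\i w)$, so that $|\Re\zeta|=|w|$. Equip $\C^{2N}$ with the potential $\varrho(|\Re\zeta|^2)$, where $\varrho$ is convex, equals the identity on a large interval, and has $\varrho'(|w|^2)\ge|dG_j(w)|$ for all $j$ and all large $w$. This is a semi-flat model, with $\vp$ the Legendre transform of the potential.

Now impose the $N$ linear equations of $\C^N$ one at a time, and then $G_1,\dots,G_r$. This gives a chain of smooth closed hypersurfaces, each with its residue form. The metric dominates $\varrho'$ times the Euclidean one. So at each stage, the gradient of the next equation has bounded Euclidean length, and its flow is complete. By Lemmas~\ref{ExpLemma} and~\ref{HypLemma} and induction, each member of the chain is reducible with its residue form multiplied by $e^u$, for any entire $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{RedProp}]
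Fix a compact set $K$. Add to $\psi$ a convex increasing function of a strictly plurisubharmonic exhaustion, vanishing near $K$, so that the metric becomes complete. The Bergman kernel expansion for $K_X$-valued sections \cite[Theorem 6.1.1]{MM} gives holomorphic maps $f=f_k:X\to\C^{N_k}$ with $k^{-1}\log|f_k|^2\to\psi$ in $C^\infty$ near $K$. Let $\mathsf F$ be a proper holomorphic embedding of $X$ in a Euclidean space. On $Y=X\times\C$, with coordinate $\tau=s+\i t$ and volume form $\Om\wedge d\tau$, consider the potential
\[
\Psi=k^{-1}\big(e^{-2t}|f|^2+2t\big)+\eps\big(|\mathsf F|^2+2t^2\big).
\]
Up to the real part of a holomorphic function, this is the squared norm of the proper embedding $(e^{\i\tau}f/\sqrt k,\sqrt\eps\,\mathsf F,\sqrt\eps\,\tau)$. So $Y$ is reducible by Lemma~\ref{EuclLemma}.

Translation in $s$ is the Hamiltonian flow of $\del_t\Psi$. On $\{s=0,\ \del_t\Psi=0\}\cong X$, the form $d^c\Psi$ restricts to $d^c\psi'$, where $\psi'=\min_t\Psi$. By \eqref{BoxEq} and Lemma~\ref{QuotLemma}, $(X,-d^c\psi',\Om)$ is reducible. As $\eps\to0$, we have $\psi'\to k^{-1}(1+\log|f|^2)$ in $C^\infty$ near $K$. Now let $k\to\infty$.
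\end{proof}

\subsection{Quantization of the lift}
\begin{proof}[Proof of Theorem~\ref{StabThm}]
{\it Step 1.} We reduce to the case of trivial tangent bundle. Let $\mathcal P\to X$ be the bundle of frames $(v_1,\dots,v_n)$ with $\Om(v_1,\dots,v_n)=1$. It is Stein with trivial tangent bundle. Equip it with the product of $\Om$ and the invariant volume form of $SL_n(\C)$, normalized to have integral $1$ over $SU(n)$, and with the potential $\psi+\eps\sum|d\mathsf F(v_i)|^2$.

The fiberwise minima of this potential form an $SU(n)$-bundle $\mathcal P_0$. Along $\mathcal P_0$, the Liouville form is the pullback of $-d^c\psi_\eps$, where $\psi_\eps$ is the minimum value. As $\eps\to0$, we have $\psi_\eps\to\psi$ in $C^\infty$ on compact sets. Move the family to $(X,-d^c\psi_\eps)$ by Moser's argument, and take preimages in $\mathcal P_0$. This gives a family in $\mathcal P$ with the same velocities and arbitrarily close weights.

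{\it Step 2.} Let $D>0$ bound $|z|$ on all $\La_b$. Add to $B$ a coordinate $\kappa\in[-3D,0]$ acting by $T_\kappa$. Give level $1$ to inner coordinates, level $2$ to $\kappa$, and level $3$ to outer coordinates. Put $\varpi_j=100\cdot2^jD$. Apply Proposition~\ref{RedProp} to the given segments at $\kappa=0$ and at $\kappa=-3D$, with $L_j\delta_j\ge10\varpi_j$.

The $j$-th rectangle of $Q$ has room for a Legendrian circle with two cusps, whose front consists of $z=0$ and $z=\varpi_j$ over $|s_j|\le L_j/2$, and which has no Reeb chords elsewhere. Let $\mathcal W$ be the Legendrian product of these circles. Its Reeb chords have length at least $200D$, since the lengths are non-zero signed sums of distinct $\varpi_j$. In $\La_0\times\mathcal W$, replace the lowest sheet over $\{|s_j|\le L_j/2\}$ by the lift of $T_\kappa\La_b$. This gives closed connected graded Legendrians $\widehat\La_{b,\kappa}\subset J^1\R^N$.

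Consider two points, on any two of these Legendrians, with the same Lagrangian projection. If they lie over the same sheet of $\mathcal W$, their heights differ by at most $8D$. Otherwise their heights differ by more than $100D$. As the $\La_b$ have embedded projections, each $\widehat\La_{b,\kappa}$ is embedded, and $\widehat\La_{0,0}$ has no Reeb chord shorter than $100D$. By \ref{S5} and \ref{S1}, the family
\[
\widehat\La_{b,\kappa}\sqcup T_{20D}\widehat\La_{0,0}
\]
has quantizations $F_{b,\kappa}$, which we normalize along the first component. Set
\[
F^-_b=F_{b,0},\qquad F^+_b=T_{3D}F_{b,-3D}.
\]

{\it Step 3.} A positive direction lifts to a non-negative velocity, because $\chi^1\le\chi^3$. The path $\kappa\mapsto T_\kappa F_{b,-\kappa}$ is non-negative as well. These directions span a convex cone, so \ref{S1} gives (i). Theorem~\ref{FlatThm} and the smallness of the error give (ii).
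\end{proof}

We record how these Legendrians intersect. Let $\Pi$ be the cube $\{\chi^2=1\}$, and put $\phi=3D(1-\chi^2)$. Near $\mathcal P_0$, the frame bundle is locally symplectomorphic to $X\times T^*SU(n)$. So Step 1 only multiplies intersections by the closed connected fiber $SU(n)$, and adds variables on which local generating functions do not depend. We omit this factor from the notation.

\begin{lemma}\label{IntLemma}
The Legendrians $\Sigma^-_b$ and $\Sigma^+_{b'}$ meet only on the lifted sheets, at points with $s\in\Pi$ and $(x,z)\in\La_{b(s)}\cap\La_{b'(s)}$. If the inner coordinates of $b$ and $b'$ vanish, then near $\Pi$ these sheets are the Legendrian products $\La_b\times j^10$ and $\La_{b'}\times j^1\phi$. Inner directions move only points over the interior of $\Pi$.
\end{lemma}
\begin{proof}
The height estimates in Step 2 exclude all intersections except on the lifted sheets. There we need $\La_{b(s)}\cap T_{\phi(s)}\La_{b'(s)}\neq\emptyset$. Hence $\phi(s)\le2D$, so $\chi^2(s)>0$ and $\chi^3=1$ near $s$. If $\chi^2(s)<1$, then $\chi^1=0$ near $s$, so $b(s)$ and $b'(s)$ are locally constant. The two sheets then have $p=0$ and $p=d\phi\ne0$, and cannot meet. The remaining claims follow from the construction.
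\end{proof}

\section{Minimizing properties}\label{MinSec}
Both minimization theorems follow from one inequality, in which sheaves no longer appear.

\begin{prop}\label{TriProp}
Let $b_0\le b_1\le b_2$ in a family in a Stein manifold, and suppose $|\theta|\le\pi$ along the segments $[b_0,b_1]$ and $[b_1,b_2]$. Then
\[
\int_{[b_0,b_1]}\int h\Im\Om\,dt\le m^0_0([b_0,b_2]).
\]
\end{prop}
\begin{proof}
Apply Theorem~\ref{StabThm} with $\alpha=0$. Let $E_{ij}$ be the cone of $F^-_{b_i}\to F^-_{b_j}$. The triangle $E_{01}\to E_{02}\to E_{12}$ gives
\[
\dim H^0(E_{01})\le\dim H^{-1}(E_{12})+\dim H^0(E_{02})\le m^0_0([b_0,b_2])+2\eta .
\]
The other even degrees of $H^*(E_{01})$ have total dimension at most $\eta$. The Euler characteristic of $H^*(E_{01})$ is within $\eta$ of the left side of the proposition. Let $\eta\to0$.
\end{proof}

\subsection{Special Lagrangians}
\begin{proof}[Proof of Theorem~\ref{MinThm}]
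Join $\La_0$ to $\La$ by a smooth path $\La_t$ in $\calO$, and consider the family $T_c\La_t$ with parameters $(t,c)$. For $C>\max|h_t|$, take $b_0=(0,-C)$, $b_1=(1,0)$, and $b_2=(0,C)$. The right side of Proposition~\ref{TriProp} vanishes, because $\La_0$ is special. Since $\int_{\La_t}\Im\Om=0$, the left side is $\calJ(\La_0)-\calJ(\La)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{LocCor}]
A Lagrangian is totally real, so it has a Stein tubular neighborhood $U$. There $\omega$ has a primitive vanishing on the Lagrangian. Apply Theorem~\ref{MinThm} in $U$.
\end{proof}

\subsection{Geodesics}
We use the observation of \cite[Appendix B]{RS} that the suspension of a geodesic satisfies a degenerate special Lagrangian equation in one dimension more.

\begin{proof}[Proof of Theorem~\ref{GeodThm}]
Let $\gamma_u$, $u\in[0,1]$, be a homotopy with fixed endpoints, starting at a geodesic $\gamma_0$. It suffices to show that $\calE(\gamma_0)\le\calE(\gamma_1)$, where $\calE=\frac12\int_0^1\|h_t\|^2dt$. After changing $\calE(\gamma_1)$ arbitrarily little, we may assume that $\gamma_u(t)=\gamma_0(t)$ for $t$ near $0$ and $1$. Extend all the $\gamma_u$, in the same way, to smooth loops in $\calO$ parameterized by $\R/3\Z$.

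Choose $C$ so that the velocity of the homotopy in $u$ is bounded by $Ct(1-t)$. Let $\beta\ge0$ be smooth, supported in $[0,1]$, and equal to $t(1-t)$ on the support of that velocity. By smoothing the corners at a small scale, we can make $\int\beta\,(\beta'')_+\,dt$ arbitrarily small. Let $\Gamma_{u,c}$ be the suspension of the loop $t\mapsto T_{c\beta(t)}\gamma_u(t)$, obtained by adjoining the coordinates $t$ and $y=h$. These Legendrians form a family over the Stein manifold $X\times T^*(\R/3\Z)$, which we equip with
\[
\Om_\eps=(\eps\,dt+\i dy)\wedge\Om .
\]

In unitary coordinates adapted to a slice, the tangent plane of a suspension is the graph of a symmetric matrix whose only non-zero entries lie in its first row $(a_0,\vec a)$ and its first column. Its angle is therefore $\theta+\arg(\eps+|\vec a|^2+\i a_0)$, which lies in $(-\pi,\pi)$. So Proposition~\ref{TriProp} applies to $b_0=(0,-C)$, $b_1=(1,0)$, and $b_2=(0,C)$.

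Let $\eps\to0$. By \cite[Appendix B]{RS}, the form $\Im\Om_0=dy\wedge\Re\Om$ restricts on $\Gamma_{u,c}$ to $(Dh/dt+c\beta'')\,dt\wedge\Re\Om$, where $Dh/dt$ is the covariant acceleration of $\gamma_u$. By the first variation formula, its integral against the velocity of the family is $-d\big(\calE(\gamma_u)+\frac12c^2V\int\beta'^2\big)$. Since $\gamma_0$ is a geodesic on the support of $\beta$, Proposition~\ref{TriProp} becomes
\[
\calE(\gamma_0)-\calE(\gamma_1)+\tfrac12C^2V\int\beta'^2\,dt\le\tfrac12C^2V\int\beta|\beta''|\,dt .
\]
Integrating by parts, $\calE(\gamma_0)-\calE(\gamma_1)\le C^2V\int\beta\,(\beta'')_+\,dt$, which is arbitrarily small.
\end{proof}

\section{Non-degeneracy of the distance}\label{DistSec}
We construct a function of pairs of Legendrians that changes along a path by no more than the path's $L^1$ length, and then bound it from below.

\subsection{The rank function}
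Consider a family with an outer coordinate $c\in[-C,C]$ acting by $T_c$. Denote its direction by $e_T$, and put $\tp=Ce_T$ and $\bt=-Ce_T$. Apply Theorem~\ref{StabThm} with $\alpha=-\pi/2$. Only finitely many segments occur below, and they can all be listed in advance. We choose $C$ large, and then $\eta$ small. In particular, $\bt\le b\le\tp$ for the parameters $b$ that we use.

Set
\[
A_b=\cone(F^-_\bt\to F^-_b),\qquad Q_{b'}=\cone(F^+_{b'}\to F^+_\tp).
\]
Let $g_{b,b'}$ be the composition $F^-_b\to F^+_\tp\to Q_{b'}$. By Lemma~\ref{IntLemma}, $\Sigma^+$ does not meet $\Sigma^-_\bt$ along $[b',\tp]$. So $\Hom^*(F^-_\bt,Q_{b'})=0$ by \ref{S2}, and $g_{b,b'}$ extends uniquely to a morphism $A_b\to Q_{b'}$. Define
\[
r(b,b')=\operatorname{rank}\big(H^0(A_b)\to H^0(Q_{b'})\big).
\]

\begin{lemma}\label{LipLemma}
If $g_{b,b'}=0$, and in particular if $b\le b'$, then $r(b,b')=0$. The function $r$ is non-decreasing in $b$ and non-increasing in $b'$. When either variable moves along a listed segment of positive Lagrangians, $r$ changes by at most $\iint h\Re\Om\,dt+\eta$.
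\end{lemma}
\begin{proof}
By uniqueness, the extensions are compatible with the morphisms $A_{b_1}\to A_{b_2}$ and $Q_{b_1}\to Q_{b_2}$ for $b_1\le b_2$. On $H^0$, the cokernel of the first and the kernel of the second have dimension at most that of $H^0$ of the cone of the segment. Apply \eqref{MorseEq}.
\end{proof}

\begin{lemma}\label{LensLemma}
Let $e$ be an inner coordinate acting by the flow of a Hamiltonian $f\ge0$. Suppose $b$ and $b'$ have zero inner coordinates, and $\La_b=\La_{b'}$ over a neighborhood $U$ of $\supp f$. Suppose $[b-e,b]$ consists of positive Lagrangians, and $b,b'$ are joined to $0$ by polygonal paths of positive Lagrangians. Let $u:F^-_b\to F^+_{b'}$ commute with the morphisms to $F^+_\tp$, and be a microlocal isomorphism on the common sheet over $U\times\operatorname{int}\Pi$. Then
\[
r(b,b'-e)\ge\int_{[b-e,b]}\int f\Re\Om\,dt-O(\eta).
\]
\end{lemma}
\begin{proof}
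Let $E^-$ and $E^+$ be the cones of $F^-_{b-e}\to F^-_b$ and $F^+_{b'-e}\to F^+_{b'}$. Both moves are induced by a single contact isotopy, whose support meets $\Sigma^-_b\cup\Sigma^+_{b'}$ only where $u$ is a microlocal isomorphism. By \ref{S1}, this isotopy acts trivially on $\cone(u)$. So $u$ induces an isomorphism $E^-\cong E^+$. By uniqueness of the extension, the morphism defining $r(b,b'-e)$ factors as
\[
A_b\to E^-\cong E^+\to Q_{b'-e}.
\]
The long exact sequences give
\[
r(b,b'-e)\ge\dim H^0(E^-)-\dim H^1(A_{b-e})-\dim H^{-1}(Q_{b'}).
\]
Adding a large multiple of $e_T$ to the directions of the given polygonal paths, we can travel from $\bt$ to $b-e$, and from $b'$ to $\tp$, by non-negative segments of positive Lagrangians. So the last two terms are $O(\eta)$ by \eqref{MorseEq}. The first is within $O(\eta)$ of the stated integral, by both parts of \eqref{MorseEq}.
\end{proof}

\subsection{Preparation of the endpoints}
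Fix distinct $\La_0,\La_1\in\calO$, with their preferred lifts. The choices in this subsection do not depend on any path between them.

Choose a point $x_*$ of the Lagrangian $\La_1$ that is not on $\La_0$. Let $G\ge0$ be a Hamiltonian supported near $x_*$, away from $\La_0$, that equals its maximum $3\delta>0$ near $x_*$. Take $G$ small enough that its flow keeps $\La_1$ positive up to time one.

\begin{lemma}\label{FlatTopLemma}
There is an isotopy from $\La_1$ to a Lagrangian $\La_1'$ through positive Lagrangians, generated by a non-positive Hamiltonian supported away from $\supp G$, with the following properties. The Legendrian $\La_1'$ meets $T_c\La_0$ for only finitely many $c$, and not for $c=\delta$. For each such $c$, the intersection is one of the following:
\begin{enumerate}
\item a single transverse point with $\mu(T\La_1',T\La_0)>0$;
\item a closed $n$-disc, near which $\La_1'=j^1u$ and $T_c\La_0=j^1u'$ with $u'\ge u$ and with gradings related by linear interpolation.
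\end{enumerate}
\end{lemma}
\begin{proof}
A small generic perturbation makes the intersections transverse, with distinct values of $c$ different from $\delta$. By \eqref{MaslovEq} and positivity, $\mu\ge0$ at each of them. Where $\mu=0$, the plane $T\La_0$ is obtained from $T\La_1$ by rotating through angles $\vartheta_j$ whose sum is the difference of the gradings. All partial rotations are then positive planes.

Use Darboux coordinates adapted to the plane halfway between the two, and apply the Morse lemma. Then $\La_0$ is the zero section and $\La_1=j^1(c-q)$, with $q$ a positive definite quadratic form. The graphs of $-\kappa\nabla^2q$, $0\le\kappa\le1$, are partial rotations. Replace $q$ by $\varrho(q)$, where $\varrho$ is convex, constant on $[0,\rho_0]$, strictly increasing afterwards, and equal to the identity beyond $\rho_1$. Then $\varrho(q)\ge q$. We can make $\rho_1$ and $\sup|t\varrho''(t)|$ arbitrarily small by taking $\rho_0\ll\rho_1$. The linear interpolation is then through positive Lagrangians, and the point becomes a disc as in (ii).
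\end{proof}

For each disc in (ii), choose a ball in $X$ in which the Lagrangians $\La_0$ and $\La_1'$ coincide and are non-empty. Also choose a ball about $x_*$ on which $G=3\delta$. In each of these balls choose a compactly supported Hamiltonian $f_j$, with $0\le f_j\le\delta$, that is not identically zero on the Lagrangian. Take $f_j$ small enough that its flow preserves positivity for times in $[-1,0]$. Let $c_0>0$ be the least of the integrals $\int_{-1}^0\int f_j\Re\Om\,dt$ along these flows.

\subsection{The lower bound}
\begin{proof}[Proof of Theorem~\ref{DistThm}]
Suppose some path from $\La_0$ to $\La_1$ has $\iint|h|\Re\Om\,dt<c_0$.

{\it Step 1. The family.} We first replace the path by a zigzag. Over a time interval of length $\tau$, it ends at $j^1u$ in a Weinstein neighborhood of its initial point, with $u=O(\tau)$ in $C^3$. Instead, move linearly up to $\frac12(u+\sqrt{u^2+\eps^2\tau^2})$, and then linearly down to $u$. For $\eps$ small, and then $\tau$ small, the resulting path lies in positive Lagrangians, has the same endpoints, and satisfies $w:=\iint|h|\Re\Om\,dt<c_0$.

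Each piece of the zigzag is induced by a non-negative Hamiltonian isotopy of $X$, run forward or backward. List these isotopies in order. After them list the isotopy of Lemma~\ref{FlatTopLemma}, viewed as a non-negative isotopy run backward, then the flow of $G$, and then the flows of the $f_j$. Denote their lifts to $X\times\R$ by $\Psi^1,\dots,\Psi^d$, and consider the family
\[
\La_b=T_c\,\Psi^d_{b_d}\cdots\Psi^1_{b_1}(\La_0).
\]
The coordinates $e_j$ of the $f_j$ are inner, and all others are outer. The $\Psi^i$ preserve the contact form. So every coordinate direction is positive, as are $\delta e_T-e_j$ and $3\delta e_T-e_G$, where $e_G$ is the coordinate of $G$.

Let $b^1$ be the parameter at the end of the zigzag, so that $\La_{b^1}=\La_1$. Let $b^2\le b^1$ be the parameter of $\La_1'$, and let $b^3=b^2+e_G$. Since $r(0,0)=0$, Lemma~\ref{LipLemma} gives
\begin{equation}\label{UpEq}
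r(b^2,0)\le r(b^1,0)\le w+O(\eta).
\end{equation}

{\it Step 2. We claim that $g_{b^2,\delta e_T}=0$.} Suppose not. The set of $c$ with $g_{b^2,ce_T}=0$ is upward closed and contains $C$. Let $c^*$ be its infimum. By \ref{S2} and Lemma~\ref{IntLemma}, we have $c^*>\delta$, and $\La_1'$ meets $T_{c^*}\La_0$ in a non-empty set $Z_0$. By \ref{S3}, the morphism $F^-_{b^2}\to F^+_\tp$ lifts to some
\[
u:F^-_{b^2}\to F^+_{c^*e_T}.
\]
It does not lift to any smaller value of $c$. So by \ref{S3} again, $u$ has non-zero image in $H^0(Z_0\times\Pi;\mh)$.

Suppose $Z_0$ is a transverse point. By Lemma~\ref{IntLemma}, the difference of the local generating functions is a non-degenerate quadratic form in $x$ plus the function $\phi(s)\ge0$. By \ref{S4}, $\mh$ is then concentrated in degree $\mu>0$, so $H^0$ vanishes. This is a contradiction.

Hence $Z_0$ is a disc. The difference of the generating functions is now non-negative, so $\mh$ is a rank one local system in degree zero on the connected set $Z_0\times\Pi$. The image of $u$ is therefore nowhere zero, and $u$ is a microlocal isomorphism on the interior. Let $e_j$ be the inner coordinate belonging to this disc. Since $0\le c^*e_T-e_j$, Lemmas~\ref{LipLemma} and~\ref{LensLemma} give
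\[
r(b^2,0)\ge r(b^2,c^*e_T-e_j)\ge c_0-O(\eta).
\]
For small $\eta$ this contradicts \eqref{UpEq}, and the claim follows.

{\it Step 3. Conclusion.} Since $\supp G$ misses $\La_0$, the Legendrians along $[b^2,b^3]$ meet neither $T_\delta\La_0$ nor $T_C\La_0$. By Lemma~\ref{IntLemma}, \ref{S2} and Step 2, we get $g_{b^3,\delta e_T}=0$. Now move the second variable along the zigzag. Lemma~\ref{LipLemma} gives
\[
r(b^3,b^1+\delta e_T)\le w+O(\eta).
\]

On the other hand, $b^3\le b':=b^1+3\delta e_T$, and the segment $[b^3,b']$ is stationary over the ball about $x_*$. So the continuation morphism $F^-_{b^3}\to F^+_{b'}$ is a microlocal isomorphism over the product of this ball with $\operatorname{int}\Pi$. Let $e_j$ be the inner coordinate belonging to the ball. Since $b^1+\delta e_T\le b'-e_j$, Lemmas~\ref{LipLemma} and~\ref{LensLemma} give
\[
r(b^3,b^1+\delta e_T)\ge r(b^3,b'-e_j)\ge c_0-O(\eta).
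\]
As $w<c_0$, this is a contradiction for small $\eta$.

Thus every path from $\La_0$ to $\La_1$ has $\iint|h|\Re\Om\,dt\ge c_0$. By the Cauchy--Schwarz inequality, its Riemannian length is at least $c_0/\sqrt V$.
\end{proof}

\end{document}
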